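\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\tgap}{\widetilde{\mathrm{gap}}}
\newcommand{\dist}{\mathrm{dist}}

\title{Concave Generalized Flows with Optimal Oracle Complexity\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a concave generalized flow, each arc transforms the flow it carries by an increasing concave function, which is given by an oracle. On a network with $n$ nodes and $m$ arcs, V\'egh's algorithm \cite{Vegh} finds an $\eps$-approximate solution with $O(m(m+n\log n)L)$ operations and queries, where $L=\log(mMU/\eps)$ and $M,U$ bound the numerical data. We give a deterministic algorithm that needs only $O(mL)$ function values, and prove that $\Omega(mL)$ queries are necessary, even with randomization and access to inverses and derivatives. The algorithm solves $O(L\log^3 m)$ ordinary minimum-cost circulation problems with polynomially bounded integer data. With current circulation algorithms, its running time is $m^{1+o(1)}L\log L$ deterministically, and within a factor $\log^{O(1)}m\cdot\log L$ of the lower bound in expectation.

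We also answer a question of V\'egh on the two errors allowed in the sink version of the problem. The error in the objective can be avoided, whereas the feasibility error cannot.
\end{abstract}

\section{Introduction}
In a {\sl generalized flow}, each arc multiplies the flow passing through it by a gain factor. Truemper \cite{Truemper} and Shigeno \cite{Shigeno} replaced this factor by an increasing concave function $\Gamma_e$. V\'egh \cite{Vegh} showed that the resulting {\sl concave generalized flow} model contains the Eisenberg--Gale program and several other market equilibrium and bargaining problems, and gave a combinatorial algorithm for arbitrary gain functions. It finds an $\eps$-approximate solution with $O(m(m+n\log n)L)$ arithmetic operations and evaluations of $\Gamma_e$ and $\Gamma_e^{-1}$. Here $L=\log(mMU/\eps)$, where $M$ bounds the node penalties and $U$ the remaining data.

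We show that the oracle complexity of this problem is $\Theta(mL)$, and that it is attained by an algorithm whose running time is nearly linear in $mL$. The algorithm only evaluates the functions $\Gamma_e$, which need not be differentiable or Lipschitz. The dependence on $L$ matters as much as the dependence on $m$: for instance, the exact Nash bargaining solutions in \cite{Vegh} are obtained with $L=\Omega(n)$.

For linear gains, fast interior point methods were given by Daitch and Spielman \cite{DS} and by Jiang, Kapralov, Li and Sidford \cite{JKLS}; the latter takes $m+n^{1.5}$ time up to polylogarithmic factors in the size, the data and $1/\eps$. For nonlinear gains, the fastest algorithm we know of is due to Jiang, Li, Sidford and Zhang \cite{JLSZ}. It is randomized and takes $(m+n\sqrt m)\log^{O(1)}m\cdot\log(W/\eps)$ time, for a complexity parameter $W$. It assumes differentiable Lipschitz functions and access to self-concordant barriers for the dual problem. That result also covers convex arc costs, which we do not consider.

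Regarding the number of queries, the closest result is by Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJLPY}. They minimize a sum of $m$ convex Lipschitz functions, each of a bounded number of variables, with $O(m\log(m/\eps))$ subgradient queries, and they prove a lower bound of $\Omega(m\log(1/\eps))$ for that problem. Their method samples from convex bodies and spends polynomial time per query. Ours uses function values alone, and its running time exceeds the optimal number of queries by only a polylogarithmic factor.

For the sink version, \cite{Vegh} allows an error both in the objective and in the constraints, and asks whether either can be avoided. We remove the objective error at the cost of another factor $L$. This also removes an additional parameter $U^*$ from the bound. The feasibility error turns out to be unavoidable.

Section~\ref{sec:def} defines the problems and states the results, and Section~\ref{sec:over} explains the ideas and their origins. Section~\ref{sec:circ} develops a subroutine for ordinary circulations. Section~\ref{sec:pl} treats piecewise linear gains, and Section~\ref{sec:conc} builds the general algorithm on this case. Section~\ref{sec:sink} deals with the sink version, Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:disc} lists what remains open.

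\section{Problem definitions}\label{sec:def}
We use the formulations of \cite{Vegh}. Let $G=(V,E)$ be a directed graph with $n$ nodes and $m\ge2$ arcs, without loops or isolated nodes. Let $d_i$ be the degree of node $i$, so that $\sum_i d_i=2m$ and $n\le 2m$. Each node has a demand $b_i\in\R$. Each arc has real capacities $\ell_{ij}\le u_{ij}$ and a continuous, concave, nondecreasing gain function $\Gamma_{ij}$ on $[\ell_{ij},u_{ij}]$. Its values are real, except that $\Gamma_{ij}(\ell_{ij})=-\infty$ is allowed if $\ell_{ij}<u_{ij}$. A {\sl pseudoflow} is a vector $f$ with $\ell\le f\le u$, and its {\sl excess} at $i$ is
\[
e_i(f)=\sum_{ji\in E}\Gamma_{ji}(f_{ji})-\sum_{ij\in E}f_{ij}-b_i .
\]
We write $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$.

In the {\sl symmetric formulation} we are given penalties $M_i>0$, and we minimize the {\sl excess discrepancy} $\kappa_f=\sum_i M_ie_i(f)^-$. A pseudoflow is {\sl $\eps$-approximate} if $\kappa_f$ is within $\eps$ of the minimum.

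In the {\sl sink formulation} we are given a node $t$. The {\sl violation} of $f$ is $\sum_{i\ne t}e_i(f)^-$, and $f$ is {\sl feasible} if its violation is $0$ and $e_t(f)>-\infty$. We maximize $e_t$ over feasible pseudoflows. An $\eps$-approximate solution has violation at most $\eps$, and $e_t$ at least the optimum minus $\eps$. On an infeasible instance, an algorithm may either report infeasibility or return a pseudoflow of violation at most $\eps$.

\subsection{Complexity model}
As in \cite{Vegh}, arithmetic operations and comparisons on real numbers are exact and take unit time, and so do oracle queries. A {\sl value query} returns $\Gamma_{ij}(x)$. An {\sl inverse query} returns the least preimage of a given value; our algorithms use these only in Theorem~\ref{thm:exact}.

Let $M=\max_i M_i$. Let $U$ bound the absolute values of all $b_i$, $\ell_{ij}$, $u_{ij}$, $\Gamma_{ij}(u_{ij})$, and of the finite values $\Gamma_{ij}(\ell_{ij})$. For the sink formulation, let $U^*\ge U$ be a given number such that $e_t\le U^*$ for all pseudoflows, and the optimum is at least $-U^*$ if the instance is feasible.

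By a {\sl small circulation problem} we mean a minimum-cost circulation problem with $O(m\log m)$ arcs, at most $n+1$ nodes in each connected component, and integer capacities and costs of absolute value $m^{O(1)}$. Solving it means finding an optimal circulation and optimal potentials. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\eps\le MU$ and $L=\log_2(mMU/\eps)$. A deterministic algorithm finds an $\eps$-approximate solution to the symmetric formulation using
\begin{enumerate}[(i)]
\item $O(mL)$ value queries,
\item the solution of $O(L\log^3m)$ small circulation problems, and
\item $O(mL(\log^5m+\log m\log L))$ further operations.
\end{enumerate}
The same holds for the sink formulation with $0<\eps\le U^*$ and $L=\log_2(mU^*/\eps)$.
\end{theorem}

A small circulation problem can be solved in expected time $m\log^{O(1)}m$, by Theorem 2.1 of the recent preprint of Wice \cite{Wice}. It can be solved deterministically in time $m^{1+o(1)}$ \cite{BCK}, with the potentials obtained from a shortest path computation \cite{HJS,Li}. Cost scaling \cite{GT} solves it in time $mn\log^{O(1)}m$. Below, $\tilde O$ hides a factor $\log^{O(1)}m\cdot\log L$.

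\begin{corollary}
Both formulations can be solved with $O(mL)$ value queries in expected time $\tilde O(mL)$, in deterministic time $\tilde O(m^{1+o(1)}L)$, or by a deterministic combinatorial algorithm in time $\tilde O(mnL)$.
\end{corollary}

The number of queries is best possible, and hence the first time bound is optimal up to the hidden factor.

\begin{theorem}\label{thm:lower}
Fix any graph $G$ as above and any $M,U,\eps>0$ with $mMU/\eps\ge1000$. Suppose that a randomized algorithm finds an $\eps$-approximate solution with probability at least $2/3$ on every symmetric instance with these parameters. Then it makes $\Omega(m\log(mMU/\eps))$ queries in the worst case, even if it may ask for values, inverse values and one-sided derivatives.
\end{theorem}

\begin{theorem}\label{thm:exact}
Consider the sink formulation, and let $0<\eps\le U$ and $L=\log_2(mU/\eps)$.
\begin{enumerate}[(a)]
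\item With $O(mL^2)$ value and inverse queries and in expected time $\tilde O(mL^2)$, one can either correctly report infeasibility, or find a pseudoflow of violation at most $\eps$ whose value $e_t$ is at least the optimum.
\item No number of queries bounded in terms of $m$, $U$ and $U^*$ suffices to find a feasible pseudoflow in every feasible instance, even for algorithms as in Theorem~\ref{thm:lower}.
\end{enumerate}
\end{theorem}

\section{Background and overview}\label{sec:over}
The algorithm of \cite{Vegh} is a scaling algorithm with node labels $\mu_i$; we work with the prices $p_i=1/\mu_i$. Its $\Delta$-phase keeps a security reserve of $d_i\Delta/p_i$ at node $i$ and performs $O(m)$ path augmentations, each of which may query every arc. We also keep a reserve of this order, and use it to absorb the error of approximating the gain functions. Our phase replaces each gain function by a piecewise linear minorant with $O(\log m)$ pieces, solves the resulting instance almost optimally, and averages the old and the new prices. This reduces our bound on the duality gap by a constant factor. Successively refined piecewise linear approximations go back to Minoux \cite{Minoux} and to Hochbaum and Shanthikumar \cite{HS}. Three difficulties have to be overcome.

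First, a phase may use only $O(1)$ new queries per arc on average. We sample each function on dyadic grids around the current flow value, and keep all samples. A single phase may have to descend through many scales. However, the gain function is nearly linear between the current flow value and the optimal one, and this bounds the total number of samples (Lemma~\ref{lem:count}). The final charging step of that proof resembles the size bound for well-separated pair decompositions \cite{CK}.

Second, the piecewise linear instance must be solved in a number of steps independent of $L$. We enforce the reserves by a logarithmic term in the dual objective, which places its minimizer within a factor $O(m)$ of the current prices. Minimizing over a box of constant multiplicative radius reduces this factor by a constant. The proof uses submodularity, in the manner of steepest descent for $L^\natural$-convex functions \cite{KS}. Inside a box, the objective is approximated by the dual of an ordinary circulation problem. This step is in the spirit of box-constrained Newton methods \cite{CMTV} and of iterative refinement \cite{AKPS}.

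Third, these circulation problems have real data of very large range. The usual reduction to polynomially bounded data \cite[Appendix C]{CKL} loses logarithms of the range, which we cannot afford. We show that reducing the duality gap by a constant factor takes a single small circulation problem, whatever the range. Contracting arcs of large capacity is a familiar device \cite{Orlin}, and hierarchies of strong components are used to handle widely varying costs in \cite{OV}.

\section{Circulations with a small duality gap}\label{sec:circ}
Consider a directed graph with at most $k$ arcs, where $k\ge2$, with real capacities $u_a>0$ and real costs $c_a$. For potentials $y$, the {\sl tension} of the arc $a=vv'$ is $t_a=y_{v'}-y_v$. Let $\pi_a(t)=u_a(t-c_a)^+$. For a circulation $0\le z\le u$, the duality gap is
\[
\gamma(z,y)=\sum_a\bigl(c_az_a+\pi_a(t_a)\bigr).
\]
By linear programming duality, this is the error of $z$ in minimizing $\sum c_az_a$ plus the error of $y$ in minimizing $\sum\pi_a(t_a)$.

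\begin{lemma}\label{lem:round}
One can find $(z,y)$ with $\gamma(z,y)\le0.9\,\gamma(0,0)$ using $O(k\log k)$ operations and one minimum-cost circulation problem with at most $k$ arcs and integer data of absolute value $k^{O(1)}$. No component of this problem has more nodes than the given graph.
\end{lemma}
\begin{proof}
Arcs between different strong components carry no flow, and their terms $\pi_a$ vanish after we shift the potentials of the components along a topological order. We may therefore assume that every arc lies on a cycle. If $\gamma(0,0)=0$ we are done. Otherwise scale the costs so that $\gamma(0,0)=\sum_au_ac_a^-=1$.

Define the {\sl width} of $a$ as $w_a=\min\{u_a,1/|c_a|\}$. Note that $w_a=u_a$ if $c_a\le0$. Let $Q=200k^4$ and $\theta=8k^3/Q<1$. The definition of the width gives
\begin{equation}\label{eq:width}
0\le z\le\theta w_a\ \Rightarrow\ z\le u_a,\ c_az\le\theta;\qquad\quad
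t\le\theta/w_a\ \Rightarrow\ \pi_a(t)\le\pi_a(0)+\theta .
\end{equation}

\smallskip\noindent{\sl Levels.}
Let $\tau_1$ be the least width, and let $\tau_{j+1}$ be the least width that is at least $Q\tau_j$, as long as there is one. Extend this sequence in both directions with ratio $Q$. Thus $\tau_{j+1}\ge Q\tau_j$, and $w_a<\tau_{j+1}$ implies $w_a<Q\tau_j$. Let $\mathcal C_j$ be the partition of the nodes into the strong components formed by the arcs of width at least $\tau_j$. The {\sl level} of $a$ is the largest $j$ such that $a$ lies on a cycle of such arcs.

Choose a residue class modulo $3$ such that the arcs with level in this class contribute at least $1/3$ to $\sum u_ac_a^-$. From now on, $j$ ranges over this class. Let $\hat c_a=c_a$ on these arcs and $\hat c_a=c_a^+$ on the others, so that $\sum_au_a(\hat c_a-c_a)\le2/3$. Let $N_j$ be the network of the arcs of levels $j-1$, $j$ and $j+1$, with each class of $\mathcal C_{j+2}$ contracted to a node. Every arc belongs to exactly one $N_j$. An arc of $N_j$ with $\hat c_a<0$ has level $j$, and hence $\hat c_a\ge-1/\tau_j$.

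\smallskip\noindent{\sl The rounded problems.}
In $N_j$, obtain $\tilde u_a$ by rounding $\min\{u_a,3kQ\tau_j\}$ down to a multiple of $\tau_j/Q$. Obtain $\tilde c_a$ by rounding $\min\{\hat c_a,k/\tau_j\}$ down to a multiple of $1/(Q^2\tau_j)$. In these units the data are integers of absolute value at most $3kQ^2$. We solve the disjoint union of the rounded problems. Let $z$ and $y^j$ be the optimal flow and potentials in $N_j$, and let $t_a$ be the tension of $y^j$. Shrinking any difference between consecutive values of $y^j$ that exceeds $k/\tau_j$ down to $k/\tau_j$ preserves complementary slackness. So we may assume $0\le y^j\le k^2/\tau_j$.

If $\hat c_a\ge k/\tau_j$, then every simple cycle through $a$ has positive rounded cost, and so $z_a=0$. Hence $(\hat c_a-\tilde c_a)z_a\le3k/Q$ on every arc.

Next we show that $u_a\ge3kQ\tau_j$ implies $t_a\le\tilde c_a$. Take an optimal circulation $z^*$ of the rounded $N_j$ that is a sum of at most $k$ flows on simple negative cycles. Since $\sum\tilde u_a\tilde c_a^-\le1+3k^2/Q\le2$, we have $\tilde c_az^*_a\le2$ on every arc. Each of the cycles contains an arc of level $j$. By the definition of the level, it also contains an arc $a'$ with $w_{a'}<Q\tau_j$. Then $u_{a'}<Q\tau_j$ or $\tilde c_{a'}\ge1/(Q\tau_j)$, and in both cases $z^*_{a'}\le2Q\tau_j$. Therefore $z^*\le2kQ\tau_j$ everywhere, and the assertion follows by complementary slackness.

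On the remaining arcs, $u_a-\tilde u_a\le\tau_j/Q$ and $t_a-\tilde c_a\le2k^2/\tau_j$. Thus every arc satisfies $u_a(t_a-\hat c_a)^+\le\tilde u_a(t_a-\tilde c_a)^++2k^2/Q$. The rounded problems have gap $0$, and consequently
\begin{equation}\label{eq:own}
\sum_a\bigl(c_az_a+\pi_a(t_a)\bigr)\le\frac23+\frac{5k^3}{Q}.
\end{equation}
It remains to correct $z$ to a circulation, and $t$ to a tension, in the original graph.

\smallskip\noindent{\sl Combining the potentials.}
The arcs of $N_j$ of width at least $\tau_{j+2}$ form an acyclic graph. Choose integers $o^j\in[0,k]$ on the nodes of $N_j$ that strictly decrease along these arcs. Let $\zeta_j=4k^2/\tau_{j+3}$ and $Y^j=y^j+\zeta_jo^j$, so that $0\le Y^j\le2k^2/\tau_j$. Regard $Y^j$ as a function on the original nodes, and let $Y=\sum_jY^j$.

Write the $Y$-tension of an arc $a$ of $N_j$ as $t_a+t'_a$. The terms $Y^{j'}$ with $j'<j$ do not contribute, because both ends of $a$ lie in one class of $\mathcal C_{j-1}$. The terms with $j'>j$ contribute at most $\zeta_j$ in total. If $w_a\ge\tau_{j+2}$, the choice of $o^j$ gives $t'_a\le0$. Otherwise $w_a<\tau_{j+3}/Q$, and $t'_a\le(k+1)\zeta_j\le\theta/w_a$.

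\smallskip\noindent{\sl Combining the flows.}
We add a flow $z'\ge0$ on the networks $N_j$ in increasing order of $j$. The invariant is that the flow $z+z'$ on the networks up to $N_j$ is balanced at every class of $\mathcal C_{j+2}$. Let $Z_j$ be the sum of this flow over all arcs. When we reach $N_j$, the earlier flow is balanced at every class $X\in\mathcal C_{j-1}$, and its total surplus at the nodes of $N_j$ is at most $Z_{j-3}$. The nodes of $N_j$ inside $X$ are strongly connected. Send their surpluses to a root along an in-tree, and from there to the deficits along an out-tree. This restores the invariant with $z'_a\le2Z_{j-3}$. By induction,
\[
Z_j\le(2k+1)Z_{j-3}+3k^2Q\tau_j\le4k^2Q\tau_j .
\]
Hence $z'_a\le8k^2Q\tau_{j-3}\le\theta\tau_{j-1}\le\theta w_a$. For large $j$ the classes are singletons, so $z+z'$ is a circulation.

We return $(z+z')/2$ and $Y/2$. By (\ref{eq:width}), the capacities are respected. By convexity, (\ref{eq:width}) and (\ref{eq:own}), the gap is at most
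\[
\frac12\Bigl(\frac23+\frac{5k^3}Q\Bigr)+\frac12(1+2k\theta)<0.9 .
\]

Tarjan's algorithm \cite{Tarjan} computes the laminar family of strong components over all width thresholds in $O(k\log k)$ time. Number the nodes so that every class is an interval, and omit the isolated nodes of each $N_j$, giving them potential $0$. Then the levels, the networks $N_j$, the surpluses of classes and the sums $Y$ can be found with balanced trees in $O(k\log k)$ time. Each rounding is a binary search of $O(\log k)$ steps.
\end{proof}

\begin{lemma}\label{lem:convex}
Let each arc $a$ of a directed graph carry a convex piecewise linear function $C_a$, with $k$ pieces in total, and suppose that $\sum_a(C_a(0)-\min C_a)\le R\eta$, where $R\ge2$ and $\eta>0$. Each of the following problems can be solved within error $\eta$ by $O(\log R)$ applications of Lemma~\ref{lem:round} to networks with $O(k)$ arcs.
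\begin{enumerate}[(a)]
\item Minimize $\sum_aC_a(z_a)$ over circulations, where the domain of $C_a$ is a closed interval containing $0$.
\item Minimize $\sum_aC_a(t_a)$ over potentials, where the domain of $C_a$ is $\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), make $0$ a breakpoint. Replace each piece to the right of $0$ by a forward arc, and each piece to the left by a backward arc. The capacity is the length of the piece, and the cost is its slope in the direction away from $0$. An unbounded piece has nonnegative cost, so we may use the total capacity of the negative arcs as its capacity. In (b), write $C_a(t)-\min C_a$ as a sum of terms $u(\pm t-c)^+$, and introduce a forward or backward arc for each term. In both cases, $\gamma(0,0)=\sum_a(C_a(0)-\min C_a)$.

Given $(z,y)$, consider the residual network of $z$ with the reduced costs $c_a-t_a$. Its gap at $(0,0)$ is $\sum_a[(u_a-z_a)(t_a-c_a)^++z_a(c_a-t_a)^+]=\gamma(z,y)$, since $\sum z_at_a=0$. In the same way, adding a pair of the residual network to $(z,y)$ gives a pair with the same gap as the residual pair. So each application of Lemma~\ref{lem:round} multiplies the gap by at most $0.9$.
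\end{proof}

\section{Piecewise linear gains}\label{sec:pl}
\subsection{Optimality conditions}
The definitions in this subsection apply to all symmetric instances with real-valued gains. A {\sl price vector} is a vector $p$ with $0<p_i\le M_i$ for all $i$. For any positive $p$, let
\begin{gather*}
\phi_{ij}(p)=\max_{\ell_{ij}\le x\le u_{ij}}\{p_j\Gamma_{ij}(x)-p_ix\},\qquad
D(p)=\sum_{ij\in E}\phi_{ij}(p)-\sum_{i\in V}b_ip_i,\\
r_{ij}(f,p)=\phi_{ij}(p)-\bigl(p_j\Gamma_{ij}(f_{ij})-p_if_{ij}\bigr)\ge0 .
\end{gather*}
A {\sl state} $(f,\kappa,p)$ consists of a pseudoflow $f$, a vector $\kappa\ge0$ with nonnegative {\sl slacks} $s_i=e_i(f)+\kappa_i$, and a price vector $p$. Since $\sum_ip_ie_i(f)=D(p)-\sum_{ij}r_{ij}(f,p)$, we have
\begin{equation}\label{eq:gap}
\gap(\kappa,p):=\sum_iM_i\kappa_i+D(p)=\sum_{ij}r_{ij}(f,p)+\sum_i\bigl((M_i-p_i)\kappa_i+p_is_i\bigr).
\end{equation}
All terms on the right are nonnegative. Hence $-D(p)$ is a lower bound on the optimum, and $f$ is $\gap(\kappa,p)$-approximate. We call the state {\sl $\Delta$-central} if
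\[
\gap(\kappa,p)\le24m\Delta\qquad\text{and}\qquad p_is_i\ge d_i\Delta/8\quad\text{for all }i\in V .
\]

\begin{claim}\label{cl:sub}
$D$ is convex and positively homogeneous, and $D(p\wedge p')+D(p\vee p')\le D(p)+D(p')$, where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum.
\end{claim}
\begin{proof}
Each $\phi_{ij}$ is a maximum of linear functions of two variables. If two positive vectors $p,p'$ in the plane are incomparable, then $p\wedge p'$ and $p\vee p'$ lie in the cone they span, and add up to $p+p'$. So they equal $\alpha p+\beta p'$ and $(1-\alpha)p+(1-\beta)p'$ for some $\alpha,\beta\in[0,1]$. The inequality for $\phi_{ij}$ follows by sublinearity.
\end{proof}

The rest of this section describes a subroutine \textsc{Center} with the following guarantee.

\begin{theorem}\label{thm:center}
Suppose that all gains are explicitly given piecewise linear functions with $O(\log m)$ pieces each. Given a $\Delta$-central state $(f,\kappa,p)$, one can find a state $(f',\kappa',q)$ with slacks $s'$ such that
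\[
\gap(\kappa',q)\le3m\Delta\qquad\text{and}\qquad q_is'_i\ge d_i\Delta/2\quad\text{for all }i\in V .
\]
This takes $O(\log^3m)$ small circulation problems and $O(m\log^5m)$ further operations.
\end{theorem}

\subsection{Finding the prices}
Keep $f$, $\kappa$ and the slacks $s$ fixed, and let $\eta=\Delta/(1000m)$. For positive $q$ define
\[
F(q)=\gap(\kappa,q)-\Delta\sum_id_i\ln\frac{q_is_i}{d_i\Delta}=D(q)-\Delta\sum_id_i\ln q_i+\text{const}.
\]
The algorithm never evaluates $F$. Centrality gives $F(p)\le30m\Delta$, and $\ln x\le x/2$ gives $F(q)\ge\gap(\kappa,q)/2\ge0$ for all price vectors $q$. All our iterates will satisfy $F(q)\le F(p)$, and hence
\begin{equation}\label{eq:60}
\gap(\kappa,q)\le60m\Delta .
\end{equation}
The function $F$ is strictly convex and tends to infinity as any price tends to $0$. So it has a unique minimizer $q^*$ among the price vectors.

Let $\omega(x)=x-1-\ln x$. If $\hat q$ minimizes $F$ over a convex set containing $q$, then
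\begin{equation}\label{eq:growth}
F(q)-F(\hat q)\ge\Delta\sum_id_i\,\omega(q_i/\hat q_i).
\end{equation}
Indeed, subtracting the right-hand side from $F$ leaves a convex function with the same directional derivatives at $\hat q$.

Let $\dist(q,q')=\max_i|\ln(q_i/q'_i)|$. By (\ref{eq:60}), $q^*_is_i\le60m\Delta\le480m\,p_is_i$. By (\ref{eq:growth}), $\omega(p_i/q^*_i)\le30m$, and so $p_i/q_i^*\le60m+2$. Therefore
\begin{equation}\label{eq:start}
\dist(p,q^*)\le\ln(480m).
\end{equation}
For a price vector $\bar q$, let $B(\bar q)$ be the set of price vectors $q$ with $\frac34\bar q\le q\le\frac43\bar q$.

\begin{lemma}\label{lem:box}
If $\hat q$ minimizes $F$ over $B(\bar q)$, then $\dist(\hat q,q^*)\le\bigl(\dist(\bar q,q^*)-\ln\frac43\bigr)^+$.
\end{lemma}
\begin{proof}
For positive vectors $x,y$ and $\lambda>1$, Claim~\ref{cl:sub} applied to $x$ and $\lambda y$ gives
\[
F(x\wedge\lambda y)+\lambda F(\lambda^{-1}x\vee y)\le F(x)+\lambda F(y)-(\lambda-1)\Delta\sum_id_i\Bigl(\ln\frac{x_i}{\lambda y_i}\Bigr)^+ .
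\]
Take any $\lambda>1$ with $\ln\lambda\ge\dist(\bar q,q^*)-\ln\frac43$. For $(x,y)=(\hat q,q^*)$, the first argument on the left lies in $B(\bar q)$, and the second is a price vector. By the minimality of $\hat q$ and $q^*$, the sum must vanish, that is, $\hat q\le\lambda q^*$. For $(x,y)=(q^*,\hat q)$, the first argument is a price vector and the second lies in $B(\bar q)$. Hence $q^*\le\lambda\hat q$.
\end{proof}

\begin{lemma}\label{lem:inbox}
Let $F(\bar q)\le F(p)$, and let $\hat q$ minimize $F$ over $B(\bar q)$. With $O(\log m)$ applications of Lemma~\ref{lem:convex}(b), each with $k=O(m\log m)$ and $R=O(m^2)$, one can find $q\in B(\bar q)$ with $F(q)\le\min\{F(\bar q),F(\hat q)+\eta\}$.
\end{lemma}
\begin{proof}
Start with $q=\bar q$. Write the points of $B(\bar q)$ as $q'_i=q_i(1+y_i)$, where $y_i$ ranges over an interval $I_i$ with $0\in I_i\subseteq[-1/2,1]$. For $\xi\in\R$ let
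\[
H_{ij}(\xi)=\max_{\ell_{ij}\le x\le u_{ij}}\bigl\{q_j(\Gamma_{ij}(x)-\Gamma_{ij}(f_{ij}))-(1+\xi)q_i(x-f_{ij})\bigr\},\qquad h_{ij}=H_{ij}-H_{ij}(0).
\]
The function $H_{ij}$ is nonnegative and convex, has $O(\log m)$ linear pieces, and satisfies $r_{ij}(f,q')=(1+y_j)H_{ij}\bigl(\frac{y_i-y_j}{1+y_j}\bigr)$. Let $c_i=\sum_{ji\in E}r_{ji}(f,q)+q_i(s_i-\kappa_i)-d_i\Delta$. By (\ref{eq:gap}),
\begin{equation}\label{eq:diff}
F(q')-F(q)=\sum_{ij}(1+y_j)\,h_{ij}\Bigl(\frac{y_i-y_j}{1+y_j}\Bigr)+\sum_i\bigl(c_iy_i+d_i\Delta\,\omega(1+y_i)\bigr).
\end{equation}
On $[-1/2,1]$ we have $y^2/4\le\omega(1+y)\le y^2$. Choose $l_0=O(\log m)$ with $2m\Delta4^{-l_0}\le\eta/32$. Let $\psi$ be the linear interpolation of $y^2$ at $0$ and at $\pm2^{-l}$, $0\le l\le l_0$. Then $y^2\le\psi(y)\le2y^2+4^{-l_0}$ on $[-1,1]$. Define
\[
S(y)=\sum_{ij}\tfrac12h_{ij}\bigl(2(y_i-y_j)\bigr)+\sum_i\bigl(c_iy_i+d_i\Delta\,\psi(y_i)\bigr).
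\]
As $h_{ij}$ is convex and vanishes at $0$, the expression $\lambda h_{ij}(\xi/\lambda)$ is nonincreasing in $\lambda>0$. Comparing $\lambda=1+y_j$ with $\lambda=1/2$ and with $\lambda=4$, we obtain, term by term,
\begin{equation}\label{eq:sandwich}
F(q')-F(q)\le S(y),\qquad S(y/8)\le\tfrac18\bigl(F(q')-F(q)\bigr)+\eta/32 .
\end{equation}

Minimizing $S$ over $\prod_iI_i$ is a problem of type (b) in Lemma~\ref{lem:convex}. To see this, add a root of potential $0$, and put the term of node $i$ on an arc from the root to $i$. Continue this term outside $I_i$ so that it increases at a rate larger than the sum of all absolute slopes in $S$. Moving $y_i$ to the nearest point of $I_i$ then never increases the objective.

The term of arc $ij$ is at least $-r_{ij}(f,q)/2$. Since $q_iy_i\le M_i-q_i$ on $I_i$, the term of node $i$ is at least
\[
-\tfrac12\Bigl(\sum_{ji\in E}r_{ji}(f,q)+q_is_i\Bigr)-(M_i-q_i)\kappa_i-d_i\Delta .
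\]
All terms vanish at $0$, and by (\ref{eq:60}) their minima add up to at least $-62m\Delta$. So Lemma~\ref{lem:convex}, with $R=O(m^2)$, minimizes $S$ within $\eta/32$. If the solution has $S(y)>0$, we replace it by $0$. We then move to the corresponding point $q'$. By (\ref{eq:sandwich}), $F$ does not increase, and
\[
F(q')-F(\hat q)\le\tfrac78\bigl(F(q)-F(\hat q)\bigr)+\eta/16 .
\]
The initial error is at most $30m\Delta$, so $O(\log m)$ steps suffice.
\end{proof}

By (\ref{eq:growth}), the output of Lemma~\ref{lem:inbox} satisfies $\omega(q_i/\hat q_i)\le1/1000$ for all $i$, and hence $\dist(q,\hat q)\le0.05<\ln\frac43$. We start from $\bar q=p$ and repeatedly replace $\bar q$ by this output. By (\ref{eq:start}) and Lemma~\ref{lem:box}, all boxes after the first $O(\log m)$ contain $q^*$. We thus obtain a price vector $q$ satisfying (\ref{eq:60}) and $F(q)\le F(q^*)+\eta$.

\subsection{Moving to a primal solution}
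Fix this $q$. For a pseudoflow $f'$ and a vector $\kappa'\ge0$, let $s'_i=e_i(f')+\kappa'_i$, and define
\begin{gather*}
\sigma_i=q_is'_i+\sum_{ji\in E}r_{ji}(f',q)=q_i\kappa'_i+\sum_{ji\in E}\bigl(q_jf'_{ji}+\phi_{ji}(q)\bigr)-\sum_{ij\in E}q_if'_{ij}-q_ib_i,\\
\Xi(f',\kappa')=\sum_{ij}r_{ij}(f',q)+\sum_i(M_i-q_i)\kappa'_i+\sum_i|\sigma_i-d_i\Delta| .
\end{gather*}
Add a root to $G$. Place $q_if'_{ij}$ on the arc $ij$, place $q_i\kappa'_i$ on an arc from the root to $i$, and place $\sigma_i$ on an arc from $i$ to the root. By the second expression for $\sigma_i$, the changes of these quantities from their values at $(f,\kappa)$ form a circulation. Each term of $\Xi$ is a nonnegative convex piecewise linear function of one of them. Also, $\Xi(f,\kappa)\le2\,\gap(\kappa,q)+2m\Delta=O(m\Delta)$. Hence Lemma~\ref{lem:convex}(a), with $R=O(m)$, minimizes $\Xi$ within $\Delta/4$.

\begin{claim}
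The minimum of $\Xi$ is at most $\Delta/4$.
\end{claim}
\begin{proof}
The subgradients of $D$ at $q^*$ are the vectors $e(f^*)$ for pseudoflows with $r_{ij}(f^*,q^*)=0$ on all arcs. Here we use that $\Gamma_{ij}$ is linear on the set of maximizers defining $\phi_{ij}(q^*)$. The optimality conditions for $q^*$ therefore give such an $f^*$ and a vector $\kappa^*\ge0$ with $(M_i-q^*_i)\kappa^*_i=0$ and $e_i(f^*)+\kappa^*_i=d_i\Delta/q^*_i$. Applying (\ref{eq:gap}) to $(f^*,\kappa^*)$ at $q$ and at $q^*$, we get
\[
\sum_{ij}r_{ij}(f^*,q)+\sum_i(M_i-q_i)\kappa^*_i+\Delta\sum_id_i\,\omega(q_i/q^*_i)=F(q)-F(q^*)\le\eta .
\]
In particular $q_i/q_i^*\in[1/2,2]$, so $|q_i/q^*_i-1|\le2\sqrt{\omega(q_i/q_i^*)}$. By the Cauchy--Schwarz inequality,
\[
\Xi(f^*,\kappa^*)\le2\eta+\Delta\sum_id_i|q_i/q^*_i-1|\le2\eta+2\sqrt{2m\Delta\eta}<\Delta/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
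We have found $(f',\kappa')$ with $\Xi(f',\kappa')\le\Delta/2$. Thus
\[
q_is'_i=\sigma_i-\sum_{ji\in E}r_{ji}(f',q)\ge d_i\Delta-\frac\Delta2,\qquad
\gap(\kappa',q)=\sum_i\bigl((M_i-q_i)\kappa'_i+\sigma_i\bigr)\le2m\Delta+\frac\Delta2 .
\]
We used Lemma~\ref{lem:convex} $O(\log^2m)$ times, on graphs with $n+1$ nodes. This amounts to $O(\log^3m)$ applications of Lemma~\ref{lem:round} with $k=O(m\log m)$.
\end{proof}

\section{The algorithm for concave gains}\label{sec:conc}
We first raise the lower capacities so that the gain functions become Lipschitz. The pseudoflow $u$ has discrepancy at most $4mMU$. Every pseudoflow satisfies $e_j(f)\le\Gamma_{ij}(f_{ij})+mU$ for each arc $ij$. Hence an optimal pseudoflow has $M_j\Gamma_{ij}(f_{ij})\ge-5mMU$.

Let $N$ be the least power of two with $N\ge8mMU/\eps$, and let $x_0,\dots,x_N$ divide $[\ell_{ij},u_{ij}]$ into equal parts. By binary search, find the least $k$ with $M_j\Gamma_{ij}(x_k)\ge-5mMU$, and replace $\ell_{ij}$ by $x_{\min\{k+1,N\}}$. This takes $O(mL)$ queries in total. An optimal pseudoflow has to be raised by at most $4U/N$ on each arc, so the optimum grows by at most $\eps/2$. By concavity, if the new domain is not a single point and is rescaled to $[0,1]$, then all slopes of $\Gamma_{ij}$ are at most
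\begin{equation}\label{eq:lip}
\Lambda_{ij}=6mMUN/M_j .
\end{equation}
It suffices to solve the new instance within $\eps/2$. Arcs whose domain is a single point need no approximation, and we ignore them in the next subsection.

\subsection{Approximating the gain functions}
Consider one gain function $\Gamma$, rescaled to $[0,1]$. For an interval $I$, let $\nu(I)$ be the largest vertical distance between $\Gamma$ and its chord over $I$. By concavity, $\nu(I)$ is at most twice the distance at the midpoint of $I$.

For a closed dyadic interval $J$, let $3J$ be the union of $J$ and its at most two dyadic neighbours of the same length. To {\sl open} $J$ is to query $\Gamma$ at the endpoints and midpoints of these intervals. We call $J$ {\sl $\delta$-flat} if on each of these intervals, $\Gamma$ exceeds the chord by at most $\delta$ at the midpoint. Initially, $[0,1]$ is opened. Let $\bar\Gamma\le\Gamma$ denote the linear interpolation of all values queried from then on.

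The subroutine \textsc{Refine}$(x,\delta)$ queries $\Gamma(x)$ and finds a shortest opened interval $J$ containing $x$. As long as $J$ is not $\delta$-flat, it replaces $J$ by a half containing $x$, and opens this half.

\begin{claim}\label{cl:refine}
After \textsc{Refine}$(x,\delta)$, we have $\bar\Gamma\bigl(\frac{x+x'}2\bigr)\ge\frac12\bigl(\Gamma(x)+\Gamma(x')\bigr)-\delta$ for all $x'\in[0,1]$.
\end{claim}
\begin{proof}
Let $J_0$ be the final interval. If $x'\in3J_0$, then $\bar\Gamma(x')\ge\Gamma(x')-2\delta$, and the claim follows from the concavity of $\bar\Gamma$. Otherwise, assume $x'>x$ by symmetry. Let $J$ be the smallest dyadic ancestor of $J_0$ with $x'\in3J$, and let $J'$ be its half containing $J_0$. Let $\xi$ be the largest multiple of $|J'|$ not exceeding $x'$. It has been queried, because all ancestors of $J_0$ have been opened. As $x'\notin3J'$, we have $\xi-x\ge|J'|\ge x'-\xi$. At $(x+x')/2$, the function $\bar\Gamma$ is thus at least the chord over $[x,\xi]$, which is at least the chord over $[x,x']$.
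\end{proof}

The function $\bar\Gamma$ may have too many pieces, so we thin it out. Return to the original scale, and fix a $\Delta$-central state $(f,\kappa,p)$ and an arc $ij$. For a price vector $q$, let
\[
g_q(x)=q_j\bigl(\Gamma_{ij}(x)-\Gamma_{ij}(f_{ij})\bigr)-q_i(x-f_{ij}).
\]
This function is concave, vanishes at $f_{ij}$, and has maximum $r_{ij}(f,q)$. Let $\delta_{ij}=\Delta/(32p_j)$, call \textsc{Refine}$(f_{ij},\delta_{ij})$, and define $\bar g$ as $g_p$ with $\bar\Gamma_{ij}$ in place of $\Gamma_{ij}$.

Consider the thresholds $\theta=\pm2^l\Delta/32$ for $l=0,1,\dots$, up to the first $l$ with $2^l/32\ge36m$. Take as breakpoints $\ell_{ij}$, $f_{ij}$, $u_{ij}$ and the endpoints of the nonempty intervals $\{x:\bar g(x)\ge\theta\}$. The {\sl model} $\tilde\Gamma_{ij}$ is the linear interpolation of $\bar\Gamma_{ij}$ at these $O(\log m)$ points. It is concave and nondecreasing, and $\tilde\Gamma_{ij}\le\Gamma_{ij}$ with equality at $f_{ij}$.

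\begin{lemma}\label{lem:model}
If $g_p(x)\ge-36m\Delta$, then
$\tilde\Gamma_{ij}\bigl(\frac34f_{ij}+\frac14x\bigr)\ge\frac34\Gamma_{ij}(f_{ij})+\frac14\Gamma_{ij}(x)-2\delta_{ij}$.
\end{lemma}
\begin{proof}
Translate so that $f_{ij}=0$, and define $\tilde g$ from $\tilde\Gamma_{ij}$ in the same way as $\bar g$. Let $x_1=x/2$. By Claim~\ref{cl:refine}, $\bar g(x_1)\ge g_p(x)/2-\Delta/32$. It therefore suffices to prove $\tilde g(x_1/2)\ge\bar g(x_1)/2-\Delta/32$.

Assume $x_1>0$ by symmetry, and let $[\xi,\xi']$ be a piece of the model containing $x_1$; then $\xi\ge0$. We have $-36m\Delta<\bar g(x_1)\le24m\Delta$. So the values of $\bar g$ on this piece, and hence those of $\tilde g$, lie between two consecutive thresholds. If these are $\pm\Delta/32$, then $\tilde g(x_1)\ge\bar g(x_1)-\Delta/16$, and we are done by concavity.

Otherwise the two thresholds have the same sign and ratio $2$. The line through $(0,0)$ and $(x_1,\bar g(x_1))$ is on or below the graph of $\tilde g$ at $\xi$, and on or above it at $x_1$. Hence $\tilde g(\lambda x_1)=\lambda\bar g(x_1)$ for some $\lambda x_1\in[\xi,x_1]$. Both $\bar g(x_1)$ and $\lambda\bar g(x_1)$ lie between the two thresholds, so $\lambda\ge1/2$. Concavity now gives $\tilde g(x_1/2)\ge\bar g(x_1)/2$.
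\end{proof}

\subsection{The main algorithm}
The algorithm is given in Figure~\ref{fig:alg}. An iteration of the while loop is called a {\sl $\Delta$-phase}. It adopts the flow computed for the models, but moves the prices only a quarter of the way towards the prices computed for the models.

\begin{figure}[htb]
\begin{center}
\fbox{\parbox{0.92\textwidth}{
\begin{tabbing}
xx\=xxxx\=xxxx\=\kill
\>\textbf{Algorithm} \textsc{Refine-and-Center}\\
\>$\Delta\leftarrow MU$; \ $f\leftarrow u$;\\
\>\textbf{for} $i\in V$ \textbf{do} $p_i\leftarrow M_i$, \ $\kappa_i\leftarrow e_i(f)^-+d_i\Delta/M_i$;\\
\>\textbf{while} $24m\Delta>\eps/2$ \textbf{do}\\
\>\>\textbf{for} $ij\in E$ \textbf{do} call \textsc{Refine}$(f_{ij},\Delta/(32p_j))$ and form the model $\tilde\Gamma_{ij}$;\\
\>\>$(f',\kappa',q)\leftarrow\textsc{Center}(f,\kappa,p)$ for the gains $\tilde\Gamma$;\\
\>\>$(f,\kappa,p)\leftarrow(f',\kappa',\frac34p+\frac14q)$;\\
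\>\>$\Delta\leftarrow\frac78\Delta$;\\
\>\textbf{return} $f$.
\end{tabbing}}}
\caption{The algorithm for the symmetric formulation}\label{fig:alg}
\end{center}
\end{figure}

\subsection{Analysis}
\begin{lemma}\label{lem:phase}
Whenever the condition of the while loop is tested, $(f,\kappa,p)$ is a $\Delta$-central state.
\end{lemma}
\begin{proof}
Initially $p_is_i\ge d_i\Delta$, $\sum M_i\kappa_i\le6m\Delta$ and $D(p)\le4m\Delta$.

Consider a phase that starts from a $\Delta$-central state, and let tildes refer to the instance with the model gains. There $(f,\kappa,p)$ has the same slacks and no larger gap, so Theorem~\ref{thm:center} applies. Let $p'=\frac34p+\frac14q$. The true slacks $s'$ of $(f',\kappa')$ are at least the model slacks, and hence $p'_is'_i\ge d_i\Delta/8$.

To bound the gap, note that it is a function of $\kappa$ plus a function of the prices. Therefore
\[
\tgap(\kappa,q)=\tgap(\kappa,p)+\tgap(\kappa',q)-\tgap(\kappa',p)\le27m\Delta .
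\]
Let $\rho_{ij}=\tilde r_{ij}(f,q)+2q_j\delta_{ij}$. Centrality gives $\sum_{ij}2q_j\delta_{ij}\le\sum_jq_jd_j\Delta/(16p_j)\le\frac12\sum_jq_js_j$. By (\ref{eq:gap}),
\begin{equation}\label{eq:rho}
\sum_{ij}\rho_{ij}+\frac14\sum_i\bigl((M_i-q_i)\kappa_i+q_is_i\bigr)\le\tgap(\kappa,q).
\end{equation}
In particular, $\rho_{ij}\le27m\Delta$.

Fix an arc $ij$. If $g_p(x)\ge-36m\Delta$, then Lemma~\ref{lem:model} gives $g_q(x)/4\le\rho_{ij}$, that is,
\[
g_{p'}(x)\le\tfrac34g_p(x)+\rho_{ij}.
\]
At a point where $g_p(x)=-36m\Delta$, the right-hand side is nonpositive. As $g_{p'}$ is concave and vanishes at $f_{ij}$, it is also nonpositive beyond such a point. Maximizing over $x$, we get $r_{ij}(f,p')\le\frac34r_{ij}(f,p)+\rho_{ij}$. The node terms of (\ref{eq:gap}) are affine in the prices, so (\ref{eq:rho}) yields
\[
\gap(\kappa,p')\le\tfrac34\gap(\kappa,p)+\tgap(\kappa,q).
\]
Subtracting $\sum_iM_i(\kappa_i-\kappa'_i)$ from both sides gives
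\[
\gap(\kappa',p')\le\tfrac34\gap(\kappa,p)+\tgap(\kappa',q)\le21m\Delta=24m\cdot\tfrac78\Delta .\qedhere
\]
\end{proof}

We turn to the number of queries. The point $x^*$ in the next lemma is not known to the algorithm.

\begin{lemma}\label{lem:count}
Let $\Gamma$ be concave on $[0,1]$ with slopes in $[0,\Lambda]$, let $0<\delta_0\le\Lambda/2$, and fix $x^*\in[0,1]$. Consider calls \textsc{Refine}$(x_k,\delta_k)$, $k=1,2,\dots$, with $\delta_k\ge\delta_0$. Suppose that the interval between $x_k$ and $x^*$ has $\nu\le v_k\delta_k$. Then the total number of queries is
\[
O\Bigl(\log(\Lambda/\delta_0)+\sum_k\log(2+v_k)\Bigr).
\]
\end{lemma}
\begin{proof}
It suffices to count the opened intervals. Let $K=\log_2(\Lambda/\delta_0)$, and let $\mu$ be the measure $-\Gamma''$ on $(0,1)$. Its total mass is at most $\Lambda$, and $\nu(I)\le|I|\mu(I)/4$ for every interval $I$. Hence every opened interval has length at least $\delta_0/\Lambda$. So only $O(K)$ opened intervals $J$ are within distance $18|J|$ of $0$, $1$ or $x^*$. We count the others that lie to the right of $x^*$; the left side is symmetric.

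For $y\in[x^*,1]$ let
\[
A(y)=\int_{(x^*,y)}(\xi-x^*)(y-\xi)\,d\mu(\xi).
\]
This is twice the area between $\Gamma$ and its chord over $[x^*,y]$. The function $A$ is continuous, convex, at most $\Lambda$, and strictly increasing where it is positive. Call $y$ a {\sl mark} if $A(y)$ is an integer power of two and $A(y)\ge\delta_0^2/(2\Lambda)$. There are $O(K)$ marks.

Let $J$ be one of the intervals to be counted, opened in a call with parameters $x,\delta,v$. Write $h=|J|$ and $X=x-x^*\ge18h$. Let $h_0\le h$ be the length of the last interval opened in this call. Its parent is not $\delta$-flat. So some interval $I\subseteq[x-4h_0,x+4h_0]$ of length $2h_0$ has $\nu(I)>\delta$, and thus $\mu(I)>2\delta/h_0$. Consequently,
\[
A(x+5h)\ge\frac X2\cdot h\cdot\frac{2\delta}{h_0}=\frac{X\delta h}{h_0}\ge\frac{\delta_0^2}{\Lambda},\qquad\text{whereas}\qquad A(x)\le2Xv\delta .
\]
The call opens $O(\log(2+v))$ intervals with $h<4vh_0$. For each of the others, $A(x+5h)\ge2A(x)$, so there is a mark in $[x,x+5h]$. By convexity,
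\[
A(x+18h)\ge3A(x+6h)-2A(x)\ge2A(x+6h),
\]
so there is also a mark in $[x+6h,x+18h]$.

Thus the segments between consecutive marks that lie in $[x,x+18h]$ have total length at least $h$. Let $J$ charge $|T|/h$ to each such segment $T$, for a total of at least $1$. A fixed segment $T$ is charged only by intervals of length $h\ge|T|/18$, and by $O(1)$ intervals of each such length. Its total charge is a geometric series of sum $O(1)$. Since there are $O(K)$ segments, there are $O(K)$ such intervals $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for the symmetric formulation]
There are $O(L)$ phases. By Lemma~\ref{lem:phase}, the final gap is at most $\eps/2$, as required.

Let $f^*$ be optimal for the instance with the raised capacities, and let $\kappa^*_i=e_i(f^*)^-$. In each phase,
\[
\sum_{ij}r_{ij}(f^*,p)\le\gap(\kappa^*,p)\le\gap(\kappa,p)\le24m\Delta .
\]
The graph of $\Gamma_{ij}$ lies below the line $x\mapsto(\phi_{ij}(p)+p_ix)/p_j$. Its vertical distances from this line at $f_{ij}$ and $f^*_{ij}$ are $r_{ij}(f,p)/p_j$ and $r_{ij}(f^*,p)/p_j$. So the hypothesis of Lemma~\ref{lem:count} holds with $x^*=f^*_{ij}$ and
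\[
v_{ij}=32\bigl(r_{ij}(f,p)+r_{ij}(f^*,p)\bigr)/\Delta .
\]
In each phase, $\sum_{ij}v_{ij}=O(m)$. Moreover, $\delta_{ij}\ge\eps/(1536mM_j)$ throughout, so (\ref{eq:lip}) gives $\log(\Lambda/\delta_0)=O(L)$ on every arc. Summing Lemma~\ref{lem:count} over the arcs gives $O(mL)$ queries.

Each call to \textsc{Refine} opens $O(L)$ intervals, so each arc has $O(L^2)$ samples. We store them in a balanced search tree. A second tree stores the partition of the domain by the endpoints of the opened intervals, each cell being labelled with the shortest opened interval that contains it. Every lookup or update takes $O(\log L)$ time. The maximizer of the concave function $\bar g$, and then each breakpoint of the model, is found by binary search. The models thus take $O(mL\log m\log L)$ time in total. Theorem~\ref{thm:center} accounts for the rest.
\end{proof}

\section{Sink version of the problem}\label{sec:sink}
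The second part of Theorem~\ref{thm:main} follows by the penalty reduction of \cite{Vegh}. Increase $b_t$ by $U^*$, and set $M_t=1$ and $M_i=1+2U^*/\eps$ for $i\ne t$. The discrepancy of $f$ is then $U^*-e_t(f)$ plus $1+2U^*/\eps$ times the violation, where $e_t$ refers to the original demand. Compute an $\eps$-approximate solution $f$ of this symmetric instance. If $\kappa_f>2U^*+\eps$, then the sink instance is infeasible, by the definition of $U^*$. Otherwise the violation is at most $\eps$, and every feasible $f'$ satisfies
\[
U^*-e_t(f)\le\kappa_f\le U^*-e_t(f')+\eps .
\]
The symmetric instance has $L=O(\log(mU^*/\eps))$. This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}(a)]
We first remove the arcs leaving $t$. Every feasible pseudoflow has $\Gamma_{tj}(f_{tj})\ge-mU$. With two inverse queries, we restrict such an arc to the part of its domain where $\Gamma_{tj}$ is at least $-mU$ and strictly increasing. This does not change the optimum. As in \cite{Vegh}, we then reverse it into an arc $jt$ with flow $-\Gamma_{tj}(f_{tj})$ and gain function $x\mapsto-\Gamma_{tj}^{-1}(-x)$, which leaves all excesses unchanged. The parameter $U$ grows by a factor of at most $m$; we keep writing $U$ for it.

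For an arc $a$ entering $t$, define the {\sl loss} $c_a(x)=\Gamma_a(u_a)-\Gamma_a(x)$. It is convex, and strictly decreasing until it reaches $0$. Maximizing $e_t$ means minimizing $c(f)=\sum_ac_a(f_a)$. Let $c^*$ be the optimum, with $c^*=\infty$ if the instance is infeasible. For $\tau\in[0,\infty]$, let $x_a(\tau)$ be the least $x$ with $c_a(x)\le\tau$, which can be found with one inverse query. Let $\eps'=\eps/4$.

To {\sl test} $\tau$, fix the flows into $t$ at the values $x_a(\tau)$, and minimize the violation within $\eps'$. This is a symmetric instance with unit penalties, once $b_t$ and the gains into $t$ are set to $0$. The test {\sl succeeds} if the violation found is at most $\eps'$. If it fails, then no feasible pseudoflow has $c(f)\le\tau$. If the test fails for $\infty$, we report infeasibility. If it succeeds for $0$, we return its solution.

Otherwise we maintain a failing value $\tau_1$ and a succeeding value $\tau_2>\tau_1$. Consider the losses at the midpoints of the intervals $[x_a(\tau_2),x_a(\tau_1)]$, and test their median, weighted by the lengths of the intervals. Either outcome halves intervals that make up at least half of the total length. After $O(L)$ tests, the total length is at most $\eps'$. Take the solution of the test for $\tau_2$, and raise the flows into $t$ to $x_a(\tau_1)$. The resulting pseudoflow $f^1$ has violation at most $2\eps'$ and $c(f^1)\le m\tau_1$. We also know that $c^*>\tau_1$. If $\tau_1=0$, we return $f^1$.

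If $\tau_1>0$, raise the lower capacity of each arc $a$ entering $t$ to $x_a(m\tau_1)$, replace its gain by $-Uc_a/(m\tau_1)\in[-U,0]$, and set $b_t=0$. For this sink instance we may take $U^*=mU$. Let $\theta=\eps'/(mU)$, and apply Theorem~\ref{thm:main} with error $\theta U/m\le\eps'$. If a pseudoflow is returned, replace each of its flows $f_a$ into $t$ by $(1-\theta)f_a+\theta u_a$, and call the result $f^2$. Its violation is at most $\eps'+2mU\theta=3\eps'$.

If $c^*\le m\tau_1$, then the new capacities retain an optimal solution. So $f^2$ exists, and by convexity
\[
c(f^2)\le(1-\theta)(c^*+\theta\tau_1)\le c^* .
\]
If $c^*>m\tau_1$, then $c(f^1)\le c^*$. We return the candidate of smaller loss. Altogether we have used Theorem~\ref{thm:main} $O(L)$ times.
\end{proof}

\section{Lower bounds}\label{sec:lower}
We use nested functions in the style of Nemirovski and Yudin \cite{NY}, and count the bits revealed by the queries, as in \cite{BGP}. The construction has to fit the flow model and to withstand inverse queries.

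For a string $\sigma\in\{\pm1\}^K$, let $\xi_0=h_0=0$, and define
\begin{gather*}
\xi_l=\xi_{l-1}+2\sigma_l4^{-l},\qquad h_l=h_{l-1}+\tfrac34\cdot24^{1-l},\qquad I_l=[\xi_l-4^{-l},\xi_l+4^{-l}],\\
\chi_l(x)=h_l+6^{-l}|x-\xi_l|,\qquad\chi=\max_{0\le l\le K}\chi_l\quad\text{on }I_0=[-1,1].
\end{gather*}
The intervals $I_l$ are nested, and the two choices of $\sigma_l$ give disjoint intervals $I_l$. On $I_{l+1}$ we have $|x-\xi_l|\le\frac34\cdot4^{-l}$, and so $\chi_l\le h_{l+1}\le\chi_{l+1}$. Outside the interior of $I_l$ we have $|x-\xi_{l+1}|\le\frac32|x-\xi_l|$, and so $\chi_{l+1}\le\chi_l$. Three properties follow.
\begin{enumerate}[(i)]
\item Outside $I_l$, the function $\chi$ depends only on $\sigma_1,\dots,\sigma_l$.
\item At both endpoints of $I_l$, it equals $h_l+24^{-l}$.
\item Its minimum is $h_K$, attained only at $\xi_K$, and $\chi\ge h_K+24^{-K}$ outside $I_K$.
\end{enumerate}
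Also, $\chi$ is convex and $1$-Lipschitz, with values in $[0,1]$. A {\sl hard arc} has the domain $[0,U/2]$ and the gain function
\[
\Gamma(f)=\tfrac U4\bigl(x-1-\chi(x)/2\bigr),\qquad\text{where }f=\tfrac U4(1+x).
\]
This function is concave and strictly increasing, has values in $[-U,0]$, and satisfies $f-\Gamma(f)=\frac U2+\frac U8\chi(x)$.

Choose $\sigma$ uniformly at random, and strengthen the oracle as follows. Suppose that $l$ bits have been revealed and a value or derivative is requested at the point $x$. As long as $l<K$ and $x\in I_l$, reveal the next bit and increase $l$. By (i), the revealed bits then determine the answer. For an inverse query, test membership in the image of $I_l$ under $\Gamma$ instead. By (ii), this image is determined by the first $l$ bits, and the two possible images of $I_{l+1}$ are disjoint. In both cases, each new bit ends the process with probability at least $1/2$. So a query reveals at most two bits in expectation, and the hidden bits remain independent and uniform.

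\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $K$ be the largest integer with $24^K<mMU/(32\eps)$. Then $K\ge1$ and $K=\Omega(\log(mMU/\eps))$. Make all arcs of $G$ hard, with independent strings, and set $b_i=0$ and $M_i=M$. All excesses are nonpositive, so
\[
\kappa_f=M\sum_{a\in E}\Bigl(\frac U2+\frac U8\chi^{(a)}(x_a)\Bigr).
\]
Suppose the algorithm makes at most $mK/40$ queries. By Markov's inequality, at most $mK/2$ bits are revealed with probability at least $0.9$. In that case, the last bit is hidden on at least $m/2$ arcs. On each of them, the output misses $I_K$ with probability at least $1/2$, independently. Thus the output misses $I_K$ on at least $m/4$ arcs with probability at least $0.45$. By (iii), its error is then at least $mMU\,24^{-K}/32>\eps$, a contradiction.
\end{proof}

The bound carries over to the sink formulation. Take $\lfloor m/2\rfloor$ nodes $j$, each with a hard arc $tj$ and an arc $jt$ with the identity gain on $[-U,U]$, and let $b=0$. The sum of all excesses is $\sum_j(\Gamma_{tj}(f_{tj})-f_{tj})$, so an $\eps$-approximate solution maximizes this sum within $2\eps$. Here we may take $U^*=mU$. For $\eps\le U$ and $mU/\eps$ above an absolute constant, $\Omega(m\log(mU^*/\eps))$ queries are therefore needed.

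\begin{proof}[Proof of Theorem~\ref{thm:exact}(b)]
Take the nodes $i,j,t$, a hard arc $ij$, an arc $ji$ with the identity gain on $[-U,U]$, and an arc $it$ with flow and gain fixed at $0$. Let $b_j=b_t=0$ and $b_i=-\frac U2-\frac U8h_K$; these demands do not depend on $\sigma$. Then $e_i+e_j=\frac U8(h_K-\chi(x))$. The instance is feasible, and every feasible pseudoflow has $x=\xi_K$. After at most $K/40$ queries, the last bit is hidden with probability at least $0.9$, so the algorithm fails with probability at least $0.45$. Here $K$ is arbitrary, while $m=3$ and $U^*=U$.
\end{proof}

\section{Discussion}\label{sec:disc}
We have determined the oracle complexity of concave generalized flows up to a constant factor, and the number of arithmetic operations up to a factor $\log^{O(1)}m\cdot\log L$. The factor $\log L$ comes only from searching among the stored samples.

Theorem~\ref{thm:exact}(a) is not known to be tight. Its additional factor $L$ is spent on finding the order of magnitude of the optimal loss, and we do not know whether $O(mL)$ queries suffice there. Theorem~\ref{thm:exact}(b) leaves open the variant, also raised in \cite{Vegh}, in which a feasible pseudoflow is part of the input.

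Finally, our bounds are stated for exact oracles and real arithmetic. Only the circulation problems are guaranteed to have short integer data. It would be useful to determine the precision needed in the rest of the algorithm, and to extend the bounds to the convex arc costs considered in \cite{JLSZ}.

\end{document}
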